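\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PG}{\mathrm{P}\Gamma}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title{Flat surface bundles and realisation of surface braids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a surface bundle over a closed surface is flat of class $C^2$ as soon as its monodromy group is not virtually cyclic and one non-separating simple closed curve has pseudo-Anosov monodromy. No largeness is required of the genus of the base or of the fibre. In particular, the Atiyah--Kodaira bundles and all atoroidal bundles are flat. A version with marked points shows that, in every genus $g\ge2$, the point-pushing subgroup $P_1(\Sigma_g)$ is realised by homeomorphisms.
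\end{abstract}

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g\ge 2$, let $\Gamma_g$ be its mapping class group and let $\PG_g^n$ be the pure mapping class group with $n$ marked points. These groups are related to the surface pure braid group by the exact sequence
$$1\longrightarrow P_n(\Sigma_g)\longrightarrow \PG_g^n\longrightarrow \Gamma_g\longrightarrow 1 .$$
An oriented $\Sigma_g$-bundle over a closed oriented surface $B$ is determined by its monodromy $\varphi:\pi_1(B)\to\Gamma_g$ \cite{EE}. Lifting $\varphi$ to $\PG_g^n$ amounts to finding $n$ disjoint sections. Splitting problems of this kind are studied in \cite{GG} for surface braids and in \cite{BG} for framed ones.

One can ask to move all the points of the fibre at once, that is, to lift $\varphi$ to the group of $C^r$ diffeomorphisms of $\Sigma_g$. The bundle is then called \emph{flat of class $C^r$}: its total space has a $C^r$ foliation transverse to the fibres. The whole group $\Gamma_g$ does not lift in large genus \cite{Mo,Mar}. On the other hand, Kotschick and Morita \cite{KM} showed that a bundle over a surface becomes flat when enough handles with trivial monodromy are added to the base. Whether the given bundle is already flat is asked in \cite{BCS,MT}. One cannot simply choose arbitrary lifts of the generators and correct the relation at a bounded cost, since commutator length is unbounded on $\mathrm{Diff}_0(\Sigma_g)$ \cite{BHW}.

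The known negative results come from framings. The central extension
\begin{equation}\label{eq:framed}
1\longrightarrow \Z\longrightarrow FP_1(\Sigma_g)\longrightarrow P_1(\Sigma_g)\longrightarrow 1
\end{equation}
of \cite{BG} has Euler number $\pm(2g-2)$. Bestvina, Church and Souto \cite{BCS} deduced from this number and Milnor's inequality that the point-pushing subgroup $P_1(\Sigma_g)\subset\PG_g^1$ does not lift to $C^1$ diffeomorphisms. They also deduced that the Atiyah--Kodaira bundles with branching order at least $3$ have no flat connection invariant under the deck group (see also \cite{Ba}). Mann and Tshishiku \cite{MT} ask whether $P_1(\Sigma_g)$ lifts to homeomorphisms.

In this paper we construct flat structures without changing the base.

\begin{thm}\label{th:main}
Let $B$ be a closed oriented surface, $g\ge2$, $n\ge0$, and let $\varphi:\pi_1(B)\to\PG_g^n$ be a homomorphism whose image is not virtually cyclic. Suppose that some non-separating simple closed curve of $B$ has pseudo-Anosov image.

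\noindent 1) If $n=0$, then $\varphi$ lifts to the group of $C^2$ diffeomorphisms of $\Sigma_g$.

\noindent 2) If $n\ge1$, then $\varphi$ lifts to the group of homeomorphisms of $\Sigma_g$ fixing the marked points.
\end{thm}

\begin{thm}\label{th:push}
For every $g\ge2$, the point-pushing subgroup $P_1(\Sigma_g)\subset\PG_g^1$ lifts to the group of homeomorphisms of $\Sigma_g$ fixing the marked point.
\end{thm}

\begin{thm}\label{th:AK}
The Atiyah--Kodaira bundles are flat of class $C^2$. So is every atoroidal surface bundle over a closed surface of genus at least $2$.
\end{thm}

Here atoroidal means that every non-trivial loop has pseudo-Anosov monodromy; such bundles exist by \cite{KL}. We do not settle the flatness question for all monodromies, and the method does not reach class $C^\infty$ (Remark~\ref{rem:reg}).

We first choose a handle of $B$ over which the monodromy is represented by two train track maps (Section~\ref{sec:handle}). Over the rest of $B$ we choose lifts by matching pairs of geodesics in the fibre (Section~\ref{sec:glue}). The surface relation then fails by a diffeomorphism which has bounded displacement and preserves a very long simple closed curve. Conjugating by a power of a train track map, we make this error small on the track and move it into a union of discs (Section~\ref{sec:move}). An error supported in these discs can be removed (Section~\ref{sec:absorb}). The theorems are deduced in Sections~\ref{sec:proof} and~\ref{sec:appl}.

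Several ideas are adapted from earlier work. Passing to generators with long monodromy by Dehn twists in the base follows \cite{GKM}, and the relation between strata and diagonal leaves is used as in \cite{GM}. The gluing of Section~\ref{sec:glue} is analogous to that of framed local systems \cite{FG}. Section~\ref{sec:absorb} is a branching form of Anderson's infinite repetition \cite{An}, combined with the subdivision of isotopies used by Mather \cite{Ma} and Tsuboi \cite{Ts}.

\section{A handle adapted to the monodromy}\label{sec:handle}

Until Section~\ref{sec:appl}, $\varphi$ satisfies the hypotheses of Theorem~\ref{th:main}. Since an abelian group containing a pseudo-Anosov class is virtually cyclic, $B$ has genus at least $2$.

\subsection{Notations}

Let $F$ be $\Sigma_g$ minus a small open disc around each marked point. Fix a hyperbolic metric on $F$ with geodesic boundary. Unless otherwise stated, a diffeomorphism of $F$ is smooth, preserves the orientation and is the identity near $\partial F$. It extends by the identity to $\Sigma_g$, and its \emph{class} is its class in $\PG_g^n$. We compose maps from right to left.

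Laminations are geodesic. A curve or a train track is \emph{$\eta$-close} to a lamination if each of its tangent lines is within $\eta$ of a tangent line to the lamination, in the projective tangent bundle. A family of curves is \emph{uniformly straight} if there is a constant $K$ such that every lift to the universal cover stays within $K$ of a geodesic, and every subarc of a lift with endpoints at distance $d$ has diameter at most $Kd+K$.

We use the following classical facts on a pseudo-Anosov class $\phi$ with attracting and repelling laminations $\lambda$ and $\lambda^-$ (see \cite{CB,FM,Iv,PH}).
\begin{itemize}
\item[(F1)] The powers $\phi^k$ converge to $\lambda$ uniformly on compact subsets of $\PML\setminus\{\lambda^-\}$. A class sending $\lambda$ into $\{\lambda,\lambda^-\}$ preserves this pair, and the stabiliser of the pair is virtually cyclic.
\item[(F2)] For an essential simple closed curve $P_0$, every Hausdorff limit of the geodesics $\phi^k[P_0]$ is the union of $\lambda$ and finitely many diagonal leaves.
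\item[(F3)] Let $\tau$ be the invariant train track given by a Markov partition. It has a neighbourhood $N$, foliated by ties, which contains $\lambda$ in its interior transversely to the ties. The curves in $N$ transverse to the ties are uniformly straight. For any class $a$, any $\eta>0$ and all large $l$, the track $a\phi^l\tau$ is isotopic to a track $\eta$-close to $a\lambda$ whose branches are longer than $1/\eta$.
\end{itemize}

\subsection{Choice of the handle}

Among the non-separating simple loops with pseudo-Anosov image, choose $\delta$ such that the foliations of $\phi=\varphi(\delta)$ have the largest number of singular points. Marked points count as singular. Let $\lambda,\lambda^-$ be the laminations of $\phi$.

The group $\pi_1(B)$ is generated by $\delta$ and the loops $\beta$ for which $(\delta,\beta)$ is a basis of the fundamental group of an embedded one-holed torus. By (F1) we can choose such a $\beta$ so that $b=\varphi(\beta)$ satisfies $b\lambda\notin\{\lambda,\lambda^-\}$. Let $H$ be the corresponding one-holed torus.

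\begin{lem}\label{lem:diag}
The class $\phi^kb\phi^l$ is pseudo-Anosov when $k$ and $l$ are large, and $\phi^kb\lambda$ converges to $\lambda$ in the Hausdorff topology.
\end{lem}

\begin{proof}
Take small disjoint compact neighbourhoods $V^+,V^-$ of $\lambda,\lambda^-$ in $\PML$, such that every pair in $V^+\times V^-$ fills. By (F1), for large $k,l$ the class $\psi=\phi^kb\phi^l$ maps the complement of $V^-$ into $V^+$, and $\psi^{-1}$ maps the complement of $V^+$ into $V^-$. So a curve $x$ outside $V^+\cup V^-$ has infinite orbit. If a power of $\psi$ fixed a curve, that curve would have zero intersection with the limit points of $\psi^jx$ for $j\to+\infty$ and for $j\to-\infty$. These limit points fill, so this is impossible. Hence $\psi$ is pseudo-Anosov, and its laminations converge in $\PML$ to $\lambda$ and $\lambda^-$ as $k,l\to\infty$.

Filling pairs of measured laminations correspond homeomorphically to quadratic differentials \cite{GaM}. After normalisation, the differential of $\psi$ therefore converges to the differential $q$ of $\phi$. A differential near $q$ has at least as many singular points as $q$, with equality only if it lies in the stratum of $q$. Since $\delta^k\beta\delta^l$ is conjugate to a non-separating simple loop, the choice of $\delta$ forces equality.

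Triangulate $q$ by saddle connections. None of them is horizontal, and the dual graph is a train track $\tau_0$ which carries $\lambda$ and has the same complementary regions. The triangulation persists near $q$ in its stratum, so $\tau_0$ carries the attracting lamination of $\psi$ for all large $k,l$. For fixed $k$ and $l\to\infty$ this lamination converges in $\PML$ to $\phi^kb\lambda$, which is thus carried by $\tau_0$. A Hausdorff limit of the $\phi^kb\lambda$ contains $\lambda$ and is carried by $\tau_0$. It has no diagonal leaf, so it equals $\lambda$.
\end{proof}

\subsection{Train track representatives}

Let $\tau$ and $N$ be given by (F3).

\begin{prop}\label{prop:model}
There are a basis $(\gamma_1,\gamma_2)$ of $\pi_1(H)$ and diffeomorphisms $G_1,G_2$ of classes $\varphi(\gamma_1),\varphi(\gamma_2)$ with the following properties, where $G=G_2$ and $N_i=G_i(N)$.
\begin{itemize}
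\item[(a)] The class of $G$ is pseudo-Anosov. Each $N_i$ lies in $\Int N$, each $G_i$ maps ties into ties, and the map of $\tau$ induced by $G$ multiplies lengths by at least $2$.
\item[(b)] The set $C=N_1\cap N_2$ is disjoint from $G(C)$ and from $G^2(C)$.
\item[(c)] Let $P_0\subset\Int N$ be a smooth simple closed curve transverse to the ties, and let $P=G^M(P_0)$. For large $M$, the curves $G_2G_1(P)$ and $G_1G_2(P)$ are in minimal position.
\end{itemize}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:diag} we can fix a large $k$ such that $\lambda_1=\phi^kb\lambda$ and $\lambda_2=\phi^{k+1}b\lambda$ lie in $\Int N$, transversely to the ties. These laminations are minimal, filling and distinct, hence transverse.

A curve which is $\eta$-close to $\lambda_i$ follows a leaf of $\lambda_i$, from any of its points, over a length which tends to infinity as $\eta\to0$. Fix $\eta$ so small that such curves lie in $\Int N$ transversely to the ties, and that a lift of a curve $\eta$-close to $\lambda_1$ meets a lift of a curve $\eta$-close to $\lambda_2$ transversely and at most once.

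Put $\gamma_1=\delta^k\beta\delta^l$ and $\gamma_2=\delta\gamma_1$. For large $l$, the class $\varphi(\gamma_2)$ is pseudo-Anosov and $\varphi(\gamma_i)\tau$ is isotopic to a track $\tau_i$ with long branches which is $\eta/2$-close to $\lambda_i$. Choose $G_i$ mapping $\tau$ onto $\tau_i$ and ties into ties, contracting the ties by a small factor $\kappa_0$. Since the branches are long, the induced map $\overline G:\tau\to\tau$ can be taken to expand by at least $2$. This gives (a).

Let $I\subset\tau$ be the projection of the finite set $\tau_1\cap\tau_2$. After a small perturbation of the tracks and of $\overline G$, the set $I$ is disjoint from $\overline G(I)$ and $\overline G^2(I)$. When $\kappa_0$ is small, $C$ projects into a small neighbourhood of $I$, which gives (b).

In coordinates in which the ties are vertical, $G_i$ sends a direction of slope $m$ to a direction whose slope differs from that of $\tau_i$ by $O(\kappa_0(1+|m|))$. Let $m_0-1$ bound the slopes of the directions $\eta$-close to $\lambda_1$ or $\lambda_2$. For small $\kappa_0$, the map $G_i$ sends directions of slope at most $m_0$ to directions $\eta$-close to $\lambda_i$, and the iterates of $G$ bring any finite slope below $m_0$. Hence, for large $M$, the curve $G_2G_1(P)$ is $\eta$-close to $\lambda_2$ and $G_1G_2(P)$ is $\eta$-close to $\lambda_1$. They form no bigon, which is (c).
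\end{proof}

Let $B'$ be the closure of $B\setminus H$ and let $\Phi=\pi_1(B')$, a free group. The commutator of $\gamma_1$ and $\gamma_2$ is conjugate to that of $\beta$ and $\delta$. After conjugating $\Phi$, the group $\pi_1(B)$ is therefore the quotient of $\langle\gamma_1,\gamma_2\rangle*\Phi$ by the relation
\begin{equation}\label{eq:rel}
\gamma_1\gamma_2=c\,\gamma_2\gamma_1 ,
\end{equation}
where $c\in\Phi$ represents $\partial B'$.

\section{Lifts over the complement of the handle}\label{sec:glue}

Fix $P_0$ as in Proposition~\ref{prop:model}(c). For large $M$ put
$$P=G^M(P_0),\qquad Q=G_2G_1(P),\qquad Q'=G_1G_2(P).$$
Thus $[Q']=\varphi(c)[Q]$, and $Q\cup Q'$ lies in the interior of the compact set
$$Z=N_1\cup G(N_1),$$
which does not depend on $P_0$ or $M$. In this section, uniform means independent of $M$.

\subsection{A polygon}

Let $\nu$ be the attracting lamination of $\varphi(\gamma_2)$ and let $\nu_0=\varphi(\gamma_2\gamma_1)\nu$. Call $\gamma\in\Phi$ \emph{good} if $\varphi(\gamma)\nu_0\ne\nu_0$. The element $c$ is good. Otherwise $\varphi(\gamma_2)$ would fix $\varphi(\gamma_1)\nu$, and $\varphi(\pi_1(H))$ would be virtually cyclic by (F1), contrary to the choice of $\beta$.

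\begin{lem}\label{lem:polygon}
The surface $B'$ can be cut into a disc along good loops which are based at a point $z\in\partial B'$ and are otherwise disjoint.
\end{lem}

\begin{proof}
Suppose that we have cut along some good loops and obtained a connected surface which is not a disc. It contains a non-separating arc joining an endpoint of the side $\partial B'$ to a copy of $z$. Sliding the end of the arc along this side gives a second such arc. The two classes differ by multiplication by $c^{\pm1}$, so one of them is good. We cut along it and continue.
\end{proof}

Lift the disc to a fundamental polygon in the universal cover of $B'$. Call its vertices $z_0,\dots,z_m$ in cyclic order, where $z_m=cz_0$ and the side $z_mz_0$ lies over $\partial B'$. The other sides are identified in pairs by the \emph{side pairings}; one pairing for each pair gives a basis of $\Phi$. If $z_k=\gamma z_0$, let $R_k$ be the closed geodesic in the class $\varphi(\gamma)[Q]$. In particular $R_0$ is isotopic to $Q$ and $R_m$ to $Q'$.

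\subsection{Bounded families of diffeomorphisms}

A diffeomorphism of trivial class has a unique lift to the universal cover which commutes with the deck group. Its \emph{displacement} is the largest distance by which this lift moves a point. A family $(h_M)$ of diffeomorphisms of the same class is \emph{bounded} if, for a fixed $h$ of that class, the displacement of $h^{-1}h_M$ is uniformly bounded. Products and inverses of bounded families are bounded. The \emph{cells} of a pair of curves are the components of the complement of their union.

\begin{lem}\label{lem:bounded}
Let $a,a'$ be classes with $a\nu\ne a'\nu$. For large $M$, let $(A,A')$ be a uniformly straight pair of curves in minimal position, in the classes $a[P]$ and $a'[P]$. Let $(R,R')$ be the corresponding geodesics.

\noindent 1) The cells of $(R,R')$ are discs whose lifts have uniformly bounded diameter, and annuli of uniformly bounded width around the components of $\partial F$.

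\noindent 2) There is a bounded family of diffeomorphisms of trivial class carrying $(A,A')$ to $(R,R')$.
\end{lem}

\begin{proof}
A complete geodesic, other than a boundary component, which does not cross $a\nu$ accumulates on $a\nu$, and therefore crosses $a'\nu$. By (F2) and compactness, $R$ and $R'$ cross at angles bounded away from zero, and a long geodesic segment which crosses neither must approach $\partial F$. This gives 1).

By uniqueness of minimal position \cite{FM}, some diffeomorphism $h$ of trivial class carries $(A,A')$ to $(R,R')$. A crossing point of lifts of $A$ and $A'$ is uniformly close to both corresponding geodesics, hence to their crossing point. So $h$ moves the vertices of the cells a bounded distance. A disc cell of $(A,A')$ is enclosed by uniformly straight arcs joining such vertices, so it lies within a bounded distance of its image. The displacement of $h$ is thus bounded outside the annular cells, whatever the choice of $h$.

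In an annular cell, take a shortest arc from $\partial F$ to $A\cup A'$. Its length is uniformly bounded. Redefine $h$ in the cell so that the lift of $h$ carries each lift of this arc to an arc of bounded length with the same initial point. Cutting along the arc reduces the estimate to the case of a disc.
\end{proof}

By 1), the family stays bounded if it is composed with any of the following maps, which we call \emph{admissible}:
\begin{itemize}
\item a diffeomorphism supported in the disc cells of $(R,R')$;
\item in each annular cell, a diffeomorphism supported in a disc which misses some geodesic crossing the cell perpendicularly to $\partial F$;
\item in each annular cell, a diffeomorphism which preserves these perpendiculars.
\end{itemize}

\subsection{The gluing}\label{sub:glue}

Let $\gamma$ be a side pairing in our basis, taking $(z_{k-1},z_k)$ to $(z_j,z_{j-1})$. Fix a diffeomorphism $h$ of class $\varphi(\gamma)$. The sides are good, so Lemma~\ref{lem:bounded} applies to $(hR_{k-1},hR_k)$. It gives a bounded family $\rho(\gamma)$ of class $\varphi(\gamma)$ such that
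$$\rho(\gamma)(R_{k-1})=R_j,\qquad \rho(\gamma)(R_k)=R_{j-1}.$$
These maps define a lift $\rho$ of $\varphi|_\Phi$.

Now go around the point $z$. Starting from $z_0$, apply the pairing of the adjacent paired side, then the pairing of the other side at the new vertex, and so on until $z_m$ is reached. The product of these pairings takes $z_0$ to $z_m$, so it equals $c$. Their images under $\rho$ carry the curve of each vertex to the curve of the next one. Therefore
$$\rho(c)(R_0)=R_m .$$
By Proposition~\ref{prop:model}(c) and Lemma~\ref{lem:bounded}, there is also a bounded family $\alpha$ of trivial class carrying $(Q,Q')$ to $(R_0,R_m)$. Hence
$$W=\alpha^{-1}\rho(c)\,\alpha$$
is a bounded family of class $\varphi(c)$ with $W(Q)=Q'$. This remains true after finitely many admissible modifications of $\alpha$ and of the $\rho(\gamma)$, their number being uniform.

\section{Errors supported in the cells}\label{sec:absorb}

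\begin{prop}\label{prop:absorb}
The bounded family $W$ can be chosen with the following property. For every diffeomorphism $s$ which is the identity on $Z$, there is a lift $\widehat\rho$ of $\varphi|_\Phi$ such that $\widehat\rho(c)=Ws^{-1}$. This lift takes values in $C^2$ diffeomorphisms if $n=0$, and in homeomorphisms fixing the marked points if $n\ge1$.
\end{prop}

\begin{proof}
\emph{Two side pairings.} Since $B'$ has positive genus, two pairs of sides of the polygon are interlaced. The corresponding dual loops cross once, and $B'$ is the boundary connected sum of their neighbourhood with another surface. After possibly inverting or exchanging them, the two pairings $x,y$ therefore satisfy
$$\Phi=\langle x,y\rangle*\Phi',\qquad c=x^{-1}y^{-1}\,w\,xy,\qquad w\in\Phi',$$
where $\Phi'$ is a suitable conjugate of the fundamental group of the other surface. Write $X=\rho(x)$ and $Y=\rho(y)$. Each of these maps sends the cells of one side of the polygon to the cells of another side.

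\medskip\noindent
\emph{A system of squares.} Fix $M$. Let $\mu$ be the number of components of $F\setminus\bigcup_kR_k$. Choose an integer $\ell$ such that
$$\kappa:=\tfrac14(\mu2^\ell)^{-1/2}>2^{-\ell}.$$
The unit square contains $\mu2^\ell+1$ disjoint squares of side $\kappa$.

A \emph{square} in $F$ will be a small positively embedded copy of $[0,1]^2$, with its coordinates, which misses $\partial F$ and all the $R_k$. All squares chosen below are disjoint. Choose a \emph{root square} $\Delta_i$ in each component of $F\setminus\bigcup_kR_k$. For each word $\omega$ of length less than $\ell$ in the letters $X,Y$, choose inductively a square $\Delta_{i,\omega}$, with $\Delta_{i,\emptyset}=\Delta_i$. We place $\Delta_{i,X\omega}$ in the image under $X$ of the cell of its source side which contains $\Delta_{i,\omega}$, and similarly for $Y$.

Every cell contains a root square. By admissible modifications of $X$ and $Y$ we can therefore arrange the following.
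\begin{itemize}
\item If $|\omega|<\ell-1$, then $X$ and $Y$ map $\Delta_{i,\omega}$ to $\Delta_{i,X\omega}$ and $\Delta_{i,Y\omega}$ by the identity in coordinates.
\item If $|\omega|=\ell-1$, they map $\Delta_{i,\omega}$ into root squares by homotheties of ratio $\kappa$. These $\mu2^\ell$ images are disjoint.
\end{itemize}
In the annular cells, it is enough to take the squares so small that they and their original images miss a perpendicular.

Choose one more subsquare in each root square, disjoint from these images, and let $S$ be the union of the subsquares. If $\Delta$ is the union of all the squares, then $S$, $X(\Delta)$ and $Y(\Delta)$ are disjoint subsets of $\Delta$. Hence the sets $\omega(S)$, for $\omega$ a positive word in $X,Y$, are pairwise disjoint. On each square of $S$, the map $\omega$ is a homothety of ratio $\kappa^{\lfloor|\omega|/\ell\rfloor}$ in coordinates.

Let $U$ be a collar of $\partial F$, disjoint from $\Delta$, on which $\rho(\Phi)$ acts trivially. The closure of $F\setminus Z$ misses $Q\cup Q'$. By admissible modifications of $\alpha$, we arrange that $\alpha$ maps its part in each disc cell into the interior of one square of $S$, and its part in each annular cell into the interior of $U$. This completes the choice of $W$.

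If $s$ is the identity on $Z$, then $\alpha s^{-1}\alpha^{-1}=\sigma\sigma'$, where $\sigma$ is supported in the interior of $S$ and $\sigma'$ in $U$. It suffices to find a lift of $\varphi|_\Phi$ sending $c$ to $\rho(c)\sigma\sigma'$, and then to conjugate it by $\alpha$.

\medskip\noindent
\emph{Removing $\sigma$.} Let $p,q$ be supported in $\Delta$, and put $v=YpY^{-1}$ and $v'=XqX^{-1}$. Replace $X$ by $Xv$ and $Y$ by $Yv'$, leaving $\rho$ unchanged on $\Phi'$. Since
$$(Xv)(Yv')=XY\,pv',\qquad (Yv')(Xv)=YX\,qv,$$
the image of $c$ becomes $(qv)^{-1}\rho(c)\,pv'$. After conjugating the new lift by $qv$, the image of $c$ is $\rho(c)\,pv'v^{-1}q^{-1}$. We must therefore solve
\begin{equation}\label{eq:pq}
p^{-1}\sigma q=(XqX^{-1})(YpY^{-1})^{-1}.
\end{equation}
We look for $p=\prod_\omega\omega p_\omega\omega^{-1}$ and $q=\prod_\omega\omega q_\omega\omega^{-1}$, with $p_\omega,q_\omega$ supported in the interior of $S$. Restricted to the sets $\omega(S)$, equation \eqref{eq:pq} reads
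\begin{equation}\label{eq:rec}
\sigma=p_\emptyset q_\emptyset^{-1},\qquad
p_{X\omega}^{-1}q_{X\omega}=q_\omega,\qquad
p_{Y\omega}^{-1}q_{Y\omega}=p_\omega^{-1}.
\end{equation}

By Smale's theorem \cite{Sm} there is a smooth isotopy $(\sigma_t)_{t\in[0,1]}$ from the identity to $\sigma$, supported in the interior of $S$. Say that $\sigma_t^{-1}\sigma_{t'}$ has \emph{level} $j$ if $|t-t'|\le2^{-j}$. Its inverse then has level $j$ too. If $t''$ is the midpoint of $t$ and $t'$, then
$$\sigma_t^{-1}\sigma_{t'}=(\sigma_{t''}^{-1}\sigma_t)^{-1}(\sigma_{t''}^{-1}\sigma_{t'}),$$
and the two elements in parentheses have level $j+1$. Starting from $p_\emptyset=\sigma$ and $q_\emptyset=\mathrm{Id}$, we can thus solve \eqref{eq:rec} inductively with $p_\omega,q_\omega$ of level $|\omega|$.

These maps are at $C^2$ distance $O(2^{-|\omega|})$ from the identity. Their conjugates by $\omega$ are at $C^2$ distance
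$$O\bigl(2^{-|\omega|}\kappa^{-|\omega|/\ell}\bigr)$$
from the identity, and this tends to $0$ because $\kappa>2^{-\ell}$. The supports are disjoint, so the products defining $p$ and $q$, and those defining their inverses, converge in the $C^2$ topology. Hence $p$ and $q$ are $C^2$ diffeomorphisms satisfying \eqref{eq:pq}. They are supported in disjoint discs, so their classes are trivial. This proves the proposition for $n=0$.

\medskip\noindent
\emph{Removing $\sigma'$.} Let $D\subset\Sigma_g$ be the union of $U$ with the discs around the marked points. The lift just obtained is the identity on $D$, and $\sigma'$ is supported in a union $A$ of annuli around the marked points. Choose a radial homeomorphism $r$, supported in $D$, such that the sets $r^j(A)$, $j\ge0$, are disjoint and shrink to the marked points. Then $u=\prod_{j\ge0}r^j\sigma'r^{-j}$ is a homeomorphism fixing the marked points, and $\sigma'=uru^{-1}r^{-1}$.

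The maps $u$ and $r$ have trivial class by the Alexander trick, and they commute with the whole lift. Multiplying the images of $x$ and $y$ by $u^{-1}$ and $r^{-1}$ multiplies the image of $c$ by $\sigma'$.
\end{proof}

\begin{rem}\label{rem:reg}
For $n=0$ the same estimate gives class $C^r$ whenever $\kappa^{r-1}>2^{-\ell}$. Taking $\ell$ large, we obtain any fixed Hölder class $r<3$. This is the threshold of Mather's method \cite{Ma} in dimension $2$.
\end{rem}

\section{Moving the error into the cells}\label{sec:move}

\subsection{Errors which preserve a long curve}

\begin{lem}\label{lem:small}
Let $N'\subset\Int N$ be compact and let $\varepsilon>0$. The curve $P_0$ can be chosen so that, for every $L$ and all sufficiently large $M$, the following holds. If $f$ has trivial class, has displacement at most $L$ and preserves $P=G^M(P_0)$, then $G^{-M}fG^M$ moves every point of $N'$ by less than $\varepsilon$.
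\end{lem}

\begin{proof}
Take a simple closed curve which runs many times over every branch of $\tau$, and spread its strands along the ties so that they are very dense in each tie. Call it $P_0$. By compactness there is $\eta>0$ such that every $x\in N'$ lies in the interior of a rectangle $E\subset N$ of diameter less than $\varepsilon$ with the following sides. Two sides lie on $P_0$. The other two, $J_+$ and $J_-$, lie on ties at distance at least $\eta$ along $\tau$ from the tie through $x$.

We work in the universal cover and keep the same letters for lifts. A lifted tie meets a lift of $P_0$ at most once. So the first two sides of $E$ lie on distinct lifts of $P_0$, which bound a closed region $\Omega$, and $J_+\cup J_-$ separates $E$ from the rest of $\Omega$. The lift of $f$ fixes the circle at infinity, so it preserves every lift of $P$ and each of its sides. It therefore preserves $G^M(\Omega)$.

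Put $y=G^M(x)$. Join $y$ to $f(y)$ by a geodesic segment, and replace the excursions of this segment outside $G^M(\Omega)$ by subarcs of the boundary lines. These lines are uniformly straight. We obtain a path in $G^M(\Omega)$ which stays within a distance $L'$ of $y$, where $L'$ depends only on $L$.

By Proposition~\ref{prop:model}(a), the arcs $G^M(J_\pm)$ lie on ties at distance at least $2^M\eta$, along a train path, from the tie through $y$. For large $M$, independently of $x$, they are further than $L'$ from $y$. The path does not meet them, so $f(y)\in G^M(E)$.
\end{proof}

\subsection{Small errors}

We use the following form of the fragmentation lemma. Let $K\subset\Int K'$ be compact subsets of the interior of $F$, and let $V_1,\dots,V_j$ be open discs in $\Int K'$ which cover $K$. For every $\eta>0$ there is $\varepsilon>0$ such that every diffeomorphism which is $\varepsilon$-close to the identity on $K'$ can be written
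$$t_1\cdots t_j\,t_0 ,$$
where $t_0$ is the identity on $K$ and, for $i\ge1$, the diffeomorphism $t_i$ is supported in $V_i$ and is $\eta$-close to the identity. Closeness is in the $C^0$ sense. This follows from \cite[Theorem 5.1]{EK} and the relative approximation of surface homeomorphisms by diffeomorphisms \cite{Mu}.

Call two diffeomorphisms of class $\varphi(\gamma_2)$ \emph{equivalent} if they are conjugate by a diffeomorphism whose class is a power of $\varphi(\gamma_2)$. Multiplying the conjugating map by a power of one of them, we see that they are then conjugate by a diffeomorphism of trivial class.

\begin{lem}\label{lem:off}
There are a compact set $N'\subset\Int N$ and $\varepsilon>0$ with the following property. If $t$ has trivial class and moves every point of $N'$ by less than $\varepsilon$, then $tG$ is equivalent to $sG$, for some diffeomorphism $s$ of trivial class which is the identity on $Z$.
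\end{lem}

\begin{proof}
We first show that, for $x\in N$, one of the points $x,G(x),\dots,G^4(x)$ lies outside $Z$. Otherwise, for $i=2,3,4$, one of $G^{i-1}(x)$ and $G^i(x)$ lies in $N_1$. Both lie in $N_2$, so one of them lies in $C$. The orbit then visits $C$ at two times which differ by $1$ or $2$, contradicting Proposition~\ref{prop:model}(b).

Let $K=N_1\cup N_2$, which contains $Z$, and let $N'$ be a compact neighbourhood of $K$ in $\Int N$. Cover $K$ by small discs $V_1,\dots,V_j$ in $\Int N'$ such that $G^{e_i}(\overline{V_i})\cap Z=\emptyset$ for some $e_i\in\{0,\dots,4\}$. Write $t=t_1\cdots t_jt_0$ as above. Note that $t_0G=G$ on $N$. Below, \emph{small} means that the $C^0$ distance to the identity tends to $0$ with $\varepsilon$.

We claim that, for $0\le i\le j$, the map $tG$ is equivalent to
$$r_i\,t_{i+1}\cdots t_j\,t_0\,G,$$
where $r_i$ is small, has trivial class and is the identity on $Z$. Take $r_0=\mathrm{Id}$. Given $r_{i-1}$, put
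$$T=r_{i-1}t_{i+1}\cdots t_jt_0G,\qquad t'=r_{i-1}t_ir_{i-1}^{-1}.$$
Then $tG$ is equivalent to $t'T$, and hence to $t''T$, where $t''=T^{e_i}t'T^{-e_i}$.

On $N$ the map $T$ is close to $G$, and it maps $N$ into itself. Therefore $t''$ is small and its support is close to $G^{e_i}(\overline{V_i})$, so that it misses $Z$ when $\varepsilon$ is small. The claim follows with $r_i=t''r_{i-1}$. Finally we take $s=r_jt_0$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:proof}

The choices are made in the following order. Take $G_1$ and $G_2=G$ from Proposition~\ref{prop:model}, then $N'$ and $\varepsilon$ from Lemma~\ref{lem:off}, then $P_0$ from Lemma~\ref{lem:small}. For all large $M$, take $W$ from Proposition~\ref{prop:absorb} and put
$$f=(G_1G_2)^{-1}\,W\,G_2G_1 .$$
By \eqref{eq:rel}, $f$ has trivial class. It preserves $P$, because $W(Q)=Q'$. Since the family $W$ is bounded, the displacement of $f$ is at most a constant $L$ independent of $M$.

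Now fix $M$ large enough for Lemma~\ref{lem:small}. Then $t=G^{-M}fG^M$ moves the points of $N'$ by less than $\varepsilon$, and
$$Gf=G^{M+1}(tG)\,G^{-M-1}.$$
By Lemma~\ref{lem:off} there are diffeomorphisms $s$ and $u$ of trivial class, with $s$ the identity on $Z$, such that $Gf=u(sG)u^{-1}$.

Put $\widehat G_1=G_1u$ and $\widehat G_2=sG$. They have classes $\varphi(\gamma_1)$ and $\varphi(\gamma_2)$, and
$$\widehat G_1\widehat G_2\widehat G_1^{-1}=G_1(Gf)G_1^{-1}=WG=(Ws^{-1})\,\widehat G_2 .$$
Proposition~\ref{prop:absorb} gives a lift $\widehat\rho$ of $\varphi|_\Phi$, of the required regularity, with $\widehat\rho(c)=Ws^{-1}$. Hence
$$\widehat G_1\widehat G_2=\widehat\rho(c)\,\widehat G_2\widehat G_1,$$
which is relation \eqref{eq:rel}. So $\widehat G_1$, $\widehat G_2$ and $\widehat\rho$ define a lift of $\varphi$. \qed

\section{Point-pushing braids and branched covers}\label{sec:appl}

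We use Kra's theorem \cite{Kr}: pushing a marked point along a loop gives a pseudo-Anosov class if and only if the loop fills the surface.

\subsection{The point-pushing subgroup}

No simple loop fills, so Theorem~\ref{th:main} does not apply directly to $P_1(\Sigma_g)$. We use the fact that the map $P_2(\Sigma_g)\to P_1(\Sigma_g)$ has sections \cite{GG}, and we choose a suitable one.

\begin{proof}[Proof of Theorem~\ref{th:push}]
Let $A=S^1\times[0,1]\subset\Sigma_g$ be a non-separating annulus, and let $\delta$ be a simple loop crossing it once. Define $\theta:\Sigma_g\to\R/\Z$ to be the second coordinate on $A$ and $0$ elsewhere.

Choose a filling loop $\xi$ which crosses $A$ exactly once, in the same direction as $\delta$. One can take $\delta\zeta^k$, where $\zeta$ fills the complement of $A$ and $k$ is large. Parametrise $\xi$ by $\R/\Z$ so that it crosses $A$ for $t\in[-\frac14,\frac14]$, with $\theta(\xi(t))=2t+\frac12$, and stays outside the interior of $A$ for the other values of $t$. Then $\theta(\xi(t))\ne t$ for all $t$. So the map $\xi\circ\theta$ has no fixed point, and
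$$x\longmapsto\bigl(x,\xi(\theta(x))\bigr)$$
induces a section $\varphi:P_1(\Sigma_g)\to P_2(\Sigma_g)\subset\PG_g^2$.

The strands of $\varphi(\delta)$ follow $\delta$ and $\xi$. Forgetting the first strand gives a pseudo-Anosov class, by Kra's theorem. So an essential curve preserved by a power of $\varphi(\delta)$ would have to bound a disc containing both marked points. Non-trivial powers of $\delta$ and $\xi$ would then be freely homotopic, which is impossible since $\xi$ fills. Hence $\varphi(\delta)$ is pseudo-Anosov.

The map $\varphi$ is injective, so Theorem~\ref{th:main} applies with $B=\Sigma_g$ and $n=2$. It remains to forget the second marked point.
\end{proof}

\begin{rem}
The extension \eqref{eq:framed} is visible in this construction. The error $\sigma'$ of Section~\ref{sec:absorb} twists around the marked points, and it is removed by infinitely many twists accumulating at them. By \cite{BCS}, no realisation can be $C^1$ at the marked point.
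\end{rem}

\subsection{Atiyah--Kodaira bundles}

Let $\Sigma$ be a closed surface of genus at least $3$ with a free orientation-preserving involution $\iota$, and let $k\ge2$. Let $\pi:B\to\Sigma$ be the covering associated with $\pi_1(\Sigma)\to H_1(\Sigma;\Z/k\Z)$. The Atiyah--Kodaira manifold is a $k$-fold cyclic cover of $B\times\Sigma$ branched along the graphs of $\pi$ and $\iota\pi$, and it fibres over $B$.

Its fibre is a cover of $\Sigma/\iota$ branched over a single point, all of whose preimages are ramified. The monodromy along a loop of $B$ is a lift of the push along the projection of that loop to $\Sigma/\iota$.

\begin{proof}[Proof of Theorem~\ref{th:AK}]
For atoroidal bundles the monodromy is injective and every essential curve has pseudo-Anosov image, so Theorem~\ref{th:main} applies at once.

For an Atiyah--Kodaira bundle, the covering $B\to\Sigma/\iota$ is regular and non-trivial. Let $\vartheta$ be a non-trivial deck transformation. It acts non-trivially on $\PML(B)$, so it moves the attracting lamination of some pseudo-Anosov class of $B$. If $\delta$ is a non-separating simple closed curve close enough to this lamination, then $\delta$ and $\vartheta(\delta)$ fill $B$. The projection of $\delta$ therefore fills $\Sigma/\iota$, and the corresponding push is pseudo-Anosov.

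Its lift to the fibre is pseudo-Anosov too, since the ramification removes any one-pronged singularity. Conjugating by a loop which does not commute with $\delta$ gives a second pseudo-Anosov class with different laminations. So the monodromy group is not virtually cyclic, and Theorem~\ref{th:main} applies.
\end{proof}

\begin{cor}
Every Atiyah--Kodaira bundle has a flat structure of class $C^0$ which is invariant under the deck group of the branched covering.
\end{cor}

\begin{proof}
Theorem~\ref{th:push} gives a flat structure on $(\Sigma/\iota)\times(\Sigma/\iota)$ in which the diagonal is a leaf. Its pull-back to $B\times\Sigma$ has the two graphs as leaves, and so lifts to the branched cover.
\end{proof}

For $k\ge3$ there is no smooth invariant flat structure \cite[Theorem 1.3]{BCS}.

\end{document}
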